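\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\newcommand{\OO}{\mathcal O}
\newcommand{\Ob}{\breve{\mathcal O}}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\BX}{\mathbb X}
\newcommand{\RZ}{\mathtt{RZ}}
\newcommand{\sRZ}{{}^{s}\mathtt{RZ}}
\newcommand{\sW}{{}^{s}W}
\newcommand{\hW}{\widehat W}
\newcommand{\tV}{\widetilde V}
\newcommand{\M}{\mathcal M}
\newcommand{\tM}{\widetilde{\mathcal M}}
\newcommand{\pM}{\mathcal M^{\mathrm{pre}}}
\newcommand{\cF}{\mathcal F}
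\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fS}{\mathfrak S}
\newcommand{\bg}{\bar{\mathfrak g}}
\newcommand{\bp}{\bar{\mathfrak p}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\Nilp}{Nilp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}

\title{Rapoport-Zink spaces for smooth group schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For any prime $p$, any smooth affine group scheme $G$ over the integers of a $p$-adic field, and any $1$-bounded cocharacter $\mu$, we show that the deformations up to quasi-isogeny of a $(G,\mu)$-display are parametrised, over all rings in which $p$ is nilpotent, by a formally smooth formal scheme. For displays over the Witt vectors this proves the representability conjecture of B\"ultel and Pappas, without its slope hypothesis. For displays over the sheared Witt vectors it extends Kim's Rapoport-Zink spaces of Hodge type to all such groups and all primes, and describes their points in arbitrary rings.
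\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $\BX$ be a $p$-divisible group over an algebraically closed field $k$ of characteristic $p$, and let $\RZ_\BX$ be the formal scheme of its deformations up to quasi-isogeny \cite{RZ}. Suppose that the Frobenius of its Dieudonn\'e module is given by a point $b$ of a reductive $\Zp$-subgroup $G\subset\GL_n$. For $p>2$, Kim \cite[Theorem~4.9.1]{Kim} constructed a formally smooth closed formal subscheme of $\RZ_\BX$ over which the tensors defining $G$ deform, and showed that it is functorial in $(G,b)$. This theorem is restricted in three ways. The prime is odd, the group is of Hodge type, and the moduli problem is posed only for formally smooth test rings.

In this paper we remove all three restrictions, as well as the assumption that $G$ is reductive. Let $\OO$ be the ring of integers of a finite extension of $\Qp$, with uniformiser $\pi$, let $W$ denote its ramified Witt vectors, and put $\Ob=W(k)$. Let $G$ be any smooth affine group scheme over $\OO$, let $b\in G(\Ob[1/\pi])$, and let $\mu$ be a cocharacter of $G_{\Ob}$ whose weights on $\Lie G$ are $\geqslant-1$. For reductive $G$ this means that $\mu$ is minuscule. Following B\"ultel and Pappas \cite{BP}, we attach to an $\Ob$-algebra $R$ with $\pi$ nilpotent the pairs
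\[
(U,g)\in G(W(R))\times G(W(R)[1/\pi])\quad\text{with}\quad g^{-1}bF(g)=U\mu^\sigma(\pi),
\]
taken up to a change of basis that respects the Hodge filtration. Here $U$ is the matrix of a display and $g$ is a quasi-isogeny. Let $\RZ_{G,\mu,b}$ be the resulting sheaf. Replacing $W(R)$ by the ring of sheared Witt vectors gives a second sheaf $\sRZ_{G,\mu,b}$. Let $d$ be the multiplicity of the weight $-1$ of $\mu$ on $\Lie G$, and $d_b$ the multiplicity of the slope $-1$ of $\Ad(b)\sigma$.

\begin{thm*}[\ref{thm:main}, \ref{thm:hodge}]
On the category of all $\Ob$-algebras in which $\pi$ is nilpotent, $\sRZ_{G,\mu,b}$ and $\RZ_{G,\mu,b}$ are represented by formal schemes that are locally formally of finite type and formally smooth over $\Ob$, of relative dimensions $d$ and $d-d_b$. They agree if $d_b=0$. They are functorial in $(G,\mu,b)$, and the inclusion of a reductive subgroup induces a closed immersion.

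In the Hodge-type case $\sRZ_{G,\mu,b}$ is a closed formal subscheme of $\RZ_\BX$ for every $p$, and it equals Kim's space if $p>2$.
\end{thm*}

B\"ultel and Pappas conjectured that $\RZ_{G,\mu,b}$ is representable when $\OO=\Zp$, $G$ is reductive and $d_b=0$ \cite[Conjecture~4.2.1]{BP}; see also \cite[Conjecture~5.2]{Dan}. They proved this for the restriction of the functor to noetherian rings, when there is a Hodge embedding under which $b$ has no slope $0$. For $\GL_n$, Bartling and Hoff \cite{BH} gave a proof of representability for nilpotent displays that avoids $p$-divisible groups. The theorem proves the conjecture in full, including the groups of type $E_6$ and $E_7$, and shows that the slope hypothesis affects only the dimension.

Hodge-type Rapoport-Zink spaces were also constructed by Howard and Pappas \cite{HP}, and Shen \cite{Shen} treated abelian type. Scholze and Weinstein \cite{SW} defined integral local Shimura varieties as functors on perfectoid spaces. Pappas and Rapoport \cite{PR} represented these by formal schemes for data of abelian type when $p\ne2$, and for types $A$ and $C$ when $p=2$. For reductive group schemes, their completions at closed points were determined by Bartling \cite{Bar} and Ito \cite{Ito}. The theory of \cite{SW,PR} allows parahoric level with singular reduction, which we do not treat, but its moduli problem does not describe points in non-reduced rings. We do not compare our spaces with it here. Lee and Madapusi have announced a theory of isogenies between the apertures of \cite{GM}, with a construction of Rapoport-Zink spaces for reductive groups as an application. We have not seen that work and do not use it.

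The proofs in \cite{Kim} and \cite{BP} take place inside the ambient space $\RZ_\BX$. No such space is available in general, so we start from the affine Deligne-Lusztig variety, which is a perfect scheme. Locally, its universal display descends to some model $Y$ of finite type. We thicken $Y$ to a formally smooth chart of the moduli sheaf whose fibres are formal discs. The main observation is that a $p$-power of each coordinate on these discs comes from a function on the chart. These functions cut out a slice on which the equivalence relation is finite and flat, and the quotient of the slice is the required formal scheme. The result is a general representability criterion (Theorem~\ref{thm:crit}) that needs no algebraisation theorem.

Slicing a chart to obtain a finite flat groupoid is a familiar device from the work of Artin and of Keel and Mori. Our infinitesimal computations extend those of Zink \cite{Zink}, B\"ultel and Pappas \cite{BP} and Lau \cite{Lau21}. The reduction to semiperfect rings is a method of Lau, also used in \cite{HL}. Sheared Witt vectors are due to Drinfeld \cite{Dri} and to Bhatt, Mathew, Vologodsky and Zhang. We prove the properties of them that we need, and we use the Dieudonn\'e theory of Hoff and Lau \cite{HL} only in the last section.

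\subsection*{Structure of the paper}
In \S\ref{sec:prelim} we fix the basic definitions, and in \S\ref{sec:defor} we study deformations. The main theorems are stated in \S\ref{sec:moduli}. Representability and functoriality are proved in \S\ref{sec:descent} and \S\ref{sec:constr}. In \S\ref{sec:hodge} we return to $p$-divisible groups.

\section{Definitions and Preliminaries}\label{sec:prelim}
\subsection{Notation}
Let $E$ be a finite extension of $\Qp$, with ring of integers $\OO$, residue field $\mathbb F_q$ and a fixed uniformiser $\pi$. We take $\pi=p$ if $E=\Qp$. Let $k$ be an algebraically closed extension of $\mathbb F_q$. We write $W$ for the ramified Witt vectors of $\OO$ \cite[\S1.2]{FF}, and put $\Ob=W(k)$ and $L=\Ob[1/\pi]$, with Frobenius $\sigma$. Reductive group schemes have connected fibres. A locally noetherian formal scheme over $\Spf\Ob$ is \emph{locally formally of finite type} if its reduced subscheme is locally of finite type over $k$.

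Let $\Nilp$ be the category of all $\Ob$-algebras in which $\pi$ is nilpotent. For $R\in\Nilp$ put $\bar R=R/\pi$, let $\Fr$ be the $q$-Frobenius of $\bar R$, and set
\[
R_\perf=\varinjlim_{\Fr}\bar R,\qquad J_m(R)=\ker\big(R\to\bar R\xrightarrow{\Fr^m}\bar R\big).
\]
For a $k$-algebra $R$, let $R_m$ be the ring $R$ regarded as an $R$-algebra through $\Fr^m$, so that $R_\perf=\varinjlim R_m$. If $R$ is \emph{semiperfect}, that is, $\Fr$ is surjective, then $R_m=R/J_m(R)$ and $R_\perf=R_\red$.

\begin{defn}
A \emph{cover} in $\Nilp$ is a finite composite of faithfully flat syntomic maps and of maps $R\to R[x_i^{1/q^\infty}]/(x_i-a_i)$, where $(a_i)$ is any family in $R$. A \emph{sheaf} is a set-valued functor on $\Nilp$ that preserves finite products and satisfies descent for covers.
\end{defn}

Adjoining roots of all elements shows that each $R$ has a cover $R'$ with $R'/\pi$ semiperfect. Moreover \emph{covers lift}: if $J\subset R$ is a nil ideal, then each cover of $R/J$ is refined by the reduction of a cover of $R$. For syntomic maps this is \cite[Tag~00T0]{St}, and for the second kind of map it is clear.

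\begin{lem}\label{lem:arc}
Let $B$ be a noetherian $k$-algebra, complete for an ideal $\fb$ with $B/\fb$ of finite type over $k$. If $s\in\fb$ is not nilpotent, then there is a $k$-algebra map $B\to k[[t]]$ that sends $\fb$ into $(t)$ and does not kill $s$.
\end{lem}
\begin{proof}
The element $s$ remains non-nilpotent in the completion of $B$ at some maximal ideal. This ideal contains $\fb$ and has residue field $k$. The completion has a one-dimensional quotient domain in which $s\ne0$, and the normalisation of this domain is $k[[t]]$.
\end{proof}

\subsection{Witt vectors and sheared Witt vectors}
For $R\in\Nilp$, the ring $W(R)$ is an $\Ob$-algebra through the Cartier map, and $F$ is $\sigma$-linear. We have $FV=\pi$ and $V(xF(y))=V(x)y$. The $n$th coordinate of $F(x)$ is $x_n^q+\pi f_n(x)$, with $f_n$ a polynomial without constant term. A Witt vector $x$ is a unit if and only if $x_0$ is.

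Let $\hW(R)$ be the set of Witt vectors whose coordinates are nilpotent and almost all zero. Since the universal polynomials are isobaric, it is an ideal stable under $F$ and $V$. Put $Q(R)=W(R)/\hW(R)$ and
\[
\sW(R)=W(R)\times_{Q(R)}\varprojlim_FQ(R).
\]
We use this formula for every $R$. For $\OO=\Zp$ it gives the ring of \cite{Dri,HL} when $R_\red$ is perfect \cite[Proposition~2.1]{HL}, so the two definitions have the same sheafification. There is an exact sequence
\begin{equation}\label{eq:sW}
0\to\hW(R)\to\sW(R)\to\varprojlim_FQ(R)\to0 .
\end{equation}
Define $u\in W(\OO)$ by $V(u)=\pi-[\pi]$. It maps to $1$ in $W(\bar R)$, hence to a unit in $W(R)$. The operator $x\mapsto V(ux)$ is injective on $Q(R)$. Its two composites with $F$ are multiplication by $\pi-[\pi]$ and by $\pi-[\pi^q]$, so it commutes with $F$ on $Q(R)$. Thus both it and $F$ act componentwise on $\sW(R)$.

We treat two cases together.
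\begin{itemize}
\item In the \emph{Witt case}, $A(R)=W(R)$ and $\tV=V$. For a nil ideal $J$ we put $A(J)=W(J)$.
\item In the \emph{sheared case}, $A(R)=\sW(R)$ and $\tV(x)=V(ux)$. For a nil ideal $J$ we put $A(J)=\hW(R)\cap W(J)$.
\end{itemize}
Put $\xi=\tV(1)$ and $\theta=F(\xi)$. In both cases
\begin{equation}\label{eq:frame}
\tV(xF(y))=\tV(x)y,\qquad \tV F=\xi,\qquad F\tV=\theta .
\end{equation}
If $R$ is a $k$-algebra then $\xi=\theta=\pi$, and if $R$ is perfect then $A(R)=W(R)$.

\begin{lem}
The map $\tV$ is a bijection from $A(R)$ onto $I(R):=\ker(A(R)\to R)$, and $I(R)$ lies in the Jacobson radical.
\end{lem}
\begin{proof}
The Witt case is clear. Let $(x,(y_n))\in\sW(R)$. The zeroth coordinate of $y_n$ is well defined in $R_\red$, and its $q^n$th power is the image of $x_0$. If $x_0=1$, then $x$ and all the $y_n$ are therefore units. If $x_0=0$, then $x=\tV x'$ and $y_n=\tV y_n'$ for unique $x'$ and $y_n'$. These form an element of $\sW(R)$, because $\tV$ is injective on $Q(R)$ and commutes with $F$ there.
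\end{proof}

Call an ideal $J\subset R$ \emph{small} if $\pi J=0$ and $a^q=0$ for all $a\in J$. Call it \emph{bounded} if $R\to R/J$ is a finite composite of quotients by small ideals. Nilpotent ideals and the ideals $J_m(R)$ are bounded. A bounded ideal need not be nilpotent, but its finitely generated subideals are.

\begin{lem}\label{lem:thick}
\begin{enumerate}
\item Let $J$ be small. Then $A(J)$ is killed by $F$, by $VW(R)$ and by $\pi$, so it is an $\bar R$-module. On it we have $\tV=V$ and $aV(x)=V(a^qx)$ for $a\in\bar R$. If moreover $J^2=0$, then $A(J)^2=0$, the map $a\mapsto[a]$ is linear on $J$, and $A(J)$ is $\prod_nV^n[J]$ in the Witt case and $\bigoplus_nV^n[J]$ in the sheared case.
\item If $J$ is bounded, then $A(R)\to A(R/J)$ is surjective with kernel $A(J)$, a nil ideal killed by a power of $\pi$. In particular $A(R)[1/\pi]=A(R/J)[1/\pi]$, and $\theta=\pi$ in this ring.
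\item The $\pi$-power torsion of $A(R)$ is $\bigcup_mA(J_m(R))$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The formula for the coordinates of $F$ gives $F(W(J))=0$. Hence $V(y)x=V(yF(x))=0$ for $x\in W(J)$, and $\pi=[\pi]+V(u)$ kills $W(J)$. The remaining assertions follow from $u_0\equiv1$ and $F(y)_0\equiv y_0^q\pmod\pi$ and from the Witt vector formulas.

(2) We may assume that $J$ is small. Then $Q(R)\to Q(R/J)$ is surjective with kernel killed by $F$, so it becomes bijective on $\varprojlim_F$. With \eqref{eq:sW} this gives surjectivity and the kernel. By (1), $x^q=[x_0]^q=0$ for $x\in W(J)$.

(3) On $A(\bar R)$ we have $\pi^m=\tV^mF^m$. An element killed by $\pi^m$ is thus killed by $F^m$. Its Witt coordinates lie in $J_m(\bar R)$, and in the sheared case its image in $\varprojlim_FQ(\bar R)$ is zero. Now use (2).
\end{proof}

\subsection{The divided Frobenius}\label{subsec:Phi}
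\begin{defn}
A \emph{datum} $(G,\mu,b)$ consists of a smooth affine group scheme $G$ over $\OO$, an element $b\in G(L)$, and a cocharacter $\mu:\Gm\to G_{\Ob}$ that is \emph{$1$-bounded}: its weights on $\fg\otimes\Ob$ are $\geqslant-1$, where $\fg=\Lie G$.
\end{defn}

We fix a datum. Let $P=P_G(\mu)$ and $N=U_G(\mu^{-1})$ be the smooth closed subgroups of $G_{\Ob}$ given by \cite[Proposition~2.1.8]{CGP}. Their Lie algebras $\fp$ and $\fn$ are the parts of weight $\geqslant0$ and $-1$, and multiplication $N\times P\to G_{\Ob}$ is an open immersion. Let $d$ be the rank of $\fn$. Let $d_b$ be the multiplicity of the slope $-1$ in the isocrystal $(\fg\otimes L,\Ad(b)\sigma)$, where $\pi$ has valuation $1$.

Grade the coordinate ring $\Ob[G]$ by giving $f$ degree $i$ if $f(\mu(z)g\mu(z)^{-1})=z^{-i}f(g)$. Then $\Ob[P]$ has degrees $\leqslant0$, so conjugation by $\mu(z)$ on $P$ makes sense for non-invertible $z$. The ring $\Ob[N]$ is positively graded and smooth, with cotangent space in degree $1$. It is therefore the symmetric algebra on its degree-one part, and $N$ is the vector group of $\fn$. Put
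\[
H(R)=\{h\in G(A(R)):\text{the image of $h$ in $G(R)$ lies in }P(R)\}.
\]
The following construction is that of \cite{BP}, in the form due to Lau \cite{Lau21} and Drinfeld.

\begin{lem}\label{lem:Phi}
Multiplication gives a bijection $(\fn\otimes I(R))\times P(A(R))\to H(R)$. There is a homomorphism $\Phi:H(R)\to G(A(R))$ with
\[
\Phi(Y\otimes\tV a)=\sigma(Y)\otimes a\in N^\sigma(A(R)),\qquad\Phi(h)=\mu^\sigma(\theta)F(h)\mu^\sigma(\theta)^{-1}
\]
for $Y\in\fn$, $a\in A(R)$ and $h\in P(A(R))$. For all $h\in H(R)$ we have $\Phi(h)=F(\mu(\pi)h\mu(\pi)^{-1})$ in $G(A(R)[1/\pi])$.
\end{lem}
\begin{proof}
Write $A=A(R)$ and $I=I(R)$. Since $I$ lies in the Jacobson radical, each $h\in H(R)$ factors through the open subscheme $NP$. This gives the bijection.

Define subgroups of $A\times A$ by
\[
\cA_i=\{(a,\theta^{-i}Fa)\}\quad(i\leqslant0),\qquad\cA_i=\{(\xi^{i-1}\tV a,a)\}\quad(i\geqslant1).
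\]
By \eqref{eq:frame}, $\cA=\bigoplus\cA_i$ is a graded ring with $\cA_0=A$, and the two projections are ring maps $\tau,\phi:\cA\to A$. The ideal generated by the $\cA_i$ with $i\neq0$ has degree-zero part $I$. Let $\Gamma\subset G(\cA)$ be the subgroup of graded homomorphisms $\gamma:\Ob[G]\to\cA$.

The complement of $NP$ is defined by a homogeneous ideal $\fa$. Modulo the $\cA_i$ with $i\ne0$, any $\gamma\in\Gamma$ is a point of the centraliser of $\mu$, which lies in $P$. Hence $(\gamma(\fa)\cA)_0+I=A$, and so $\gamma(\fa)\cA=\cA$. Thus $\gamma$ is the product of a graded point of $N$ and a graded point of $P$. These points form the groups $\fn\otimes\cA_1$ and $P(A)$, so $\tau:\Gamma\to H(R)$ is bijective. Put $\Phi=\phi\circ\tau^{-1}$. The last assertion holds because $\phi=\pi^{-i}F\tau$ on $\cA_i$ after inverting $\pi$.
\end{proof}

By Lemmas~\ref{lem:thick} and~\ref{lem:Phi} and smoothness, the maps $G(A(R))\to G(A(R/J))$ and $H(R)\to H(R/J)$ are surjective for bounded $J$. We write $H(J)$ for the kernel of the second.

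\subsection{Affine Deligne-Lusztig varieties}\label{subsec:ADLV}
In this subsection $R$ is a perfect $k$-algebra. Embedding $G$ in some $\GL_n$ and diagonalising $\mu$, one sees that
\begin{equation}\label{eq:stab}
H(R)=\{h\in G(W(R)):\mu(\pi)h\mu(\pi)^{-1}\in G(W(R))\}.
\end{equation}
Indeed, for $h$ in the right side the entries of negative weight are divisible by $\pi$, and the other inclusion is given by $\Phi$.

Let $\Gr_G$ be the \'etale sheaf attached to $R\mapsto G(W(R)[1/\pi])/G(W(R))$. Let $X=X^G_\mu(b)\subset\Gr_G$ consist of the classes of those $g$ such that, \'etale locally, $g^{-1}bF(g)\in G(W(R))\mu^\sigma(\pi)G(W(R))$. We use three known results.
\begin{itemize}
\item $\Gr_{\GL_n}$ is an increasing union of perfections of projective schemes along closed immersions \cite[Corollary~9.6]{BS}.
\item There is a closed embedding $G\subset\GL_n$ for which $\Gr_G\to\Gr_{\GL_n}$ is an immersion. If $G$ is reductive, then this map is a closed immersion for every closed embedding \cite[\S1.4]{Zhu}.
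\item For $\GL_n$, any $b$ and any cocharacter, the affine Deligne-Lusztig variety is a scheme locally perfectly of finite type \cite[Lemma~1.1]{HV}. (There $k=\overline{\mathbb F}_q$; the general case follows by $\sigma$-conjugating $b$ and changing the base.)
\end{itemize}

\begin{lem}\label{lem:ADLV}
$X$ is a separated perfect scheme, locally perfectly of finite type over $k$. If $G$ is reductive, then $X$ is closed in $\Gr_G$.
\end{lem}
\begin{proof}
By \eqref{eq:stab}, the orbit map of $\mu^\sigma(\pi)^{-1}\in\Gr_G(k)$ gives a monomorphism $(G_k/P^\sigma_k)_\perf\to\Gr_G$. Its image is constructible and homogeneous, hence locally closed. The map to this image is generically an isomorphism of perfect schemes, hence an isomorphism by homogeneity. If $G$ is reductive, the orbit is proper and so closed. Now $X$ is the locus where $F(g)^{-1}b^{-1}g$ lies in the orbit. It is therefore locally closed in $\Gr_G$, and so in $X^{\GL_n}_\mu(b)$.
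\end{proof}

\begin{lem}\label{lem:const}
Let $(D,\varphi)$ be an isocrystal over $L$, and assume that $R$ is a domain. Every element of $D\otimes_LW(R)[1/\pi]$ fixed by $\varphi\otimes F$ lies in $D$.
\end{lem}
\begin{proof}
By the Dieudonn\'e-Manin theorem, $D$ has a basis with $\varphi^re_i=\pi^{s_i}e_i$ for some $r>0$. The coordinates of a fixed element satisfy $\pi^{s_i}F^r(z_i)=z_i$. If $s_i\ne0$ then $z_i=0$, since $F$ preserves the $\pi$-adic order. If $s_i=0$ then $z_i\in W(\mathbb F_{q^r})[1/\pi]$.
\end{proof}

\section{Deformations of displays with a quasi-isogeny}\label{sec:defor}
\subsection{Displays with a quasi-isogeny}
\begin{defn}
For $R\in\Nilp$ let
\[
\tM(R)=\{(U,g)\in G(A(R))\times G(A(R)[1/\pi]):g^{-1}bF(g)=U\mu^\sigma(\pi)\}.
\]
The group $H(R)$ acts by $(U,g)h=(h^{-1}U\Phi(h),gh)$. We put $\pM(R)=\tM(R)/H(R)$.
\end{defn}

\begin{lem}\label{lem:perfpts}
For perfect $R$, the map $\pM(R)\to X(R)$ given by $(U,g)\mapsto g$ is injective. Every point of $X(R)$ is \'etale locally in its image.
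\end{lem}
\begin{proof}
If $(U,g)$ and $(U',gh)$ lie in $\tM(R)$ with $h\in G(W(R))$, then $F(\mu(\pi)h\mu(\pi)^{-1})=U^{-1}hU'$. So $h\in H(R)$ by \eqref{eq:stab}, and the two pairs are equivalent. If $g^{-1}bF(g)=U_1\mu^\sigma(\pi)U_2$, then $gF^{-1}(U_2)^{-1}$ defines a point of $\tM(R)$.
\end{proof}

\subsection{Linearisation}
Fix $z=(U,g)\in\tM(R)$. Put $\bg=\fg\otimes\bar R$ and $\bp=\fp\otimes\bar R$. Let $\beta$ be the $\Fr$-semilinear endomorphism $\Ad(U)\circ(1\otimes\Fr)\circ\mathrm{pr}_\fn$ of $\bg$, where $\mathrm{pr}_\fn$ is the projection with kernel $\bp$.

\begin{lem}\label{lem:fitting}
For $m\gg0$, the submodule $\bg_\infty$ spanned by $\beta^m(\bg)$ is independent of $m$, and is a direct summand of rank $d_b$. Its formation commutes with base change, the linearisation of $\beta|_{\bg_\infty}$ is bijective, and $\bp\oplus\bg_\infty$ is a direct summand of $\bg$.
\end{lem}
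\begin{proof}
Suppose first that $R$ is a perfect field. Then $\pi\Ad(U\mu^\sigma(\pi))F$ preserves $\fg\otimes W(R)$ and reduces to $\beta$. Through $g$, its slopes are those of $\Ad(b)\sigma$ plus one. So $\bg=\bg_\infty\oplus\bg_{\mathrm{nil}}$, with $\beta$ bijective on the first summand, which has dimension $d_b$, and nilpotent on the second. Also $\bp\subset\bg_{\mathrm{nil}}$.

In general let $B_m$ be the matrix of $\beta^m$, so that $B_{m+n}=B_m\Fr^m(B_n)$. Take $n$ to be the rank of $\fg$. By the case of fields, the minors of $B_n$ of size $d_b+1$ are nilpotent. Those of $B_{m+n}$ therefore vanish for $m\gg0$, while its minors of size $d_b$ generate the unit ideal. The images of these matrices are thus decreasing direct summands of rank $d_b$, so they are equal. The linearisation of $\beta|_{\bg_\infty}$ is surjective, hence bijective. The last assertion can be checked on geometric fibres.
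\end{proof}

Put $\fs=\bg_\infty$ in the Witt case and $\fs=0$ in the sheared case, and let
\[
\cT_z=\bg/(\bp\oplus\fs).
\]
This is a projective $\bar R$-module, of rank $d-d_b$ and $d$ respectively.

Let $J\subset R$ be small. By Lemma~\ref{lem:thick}(1) we can define
\[
\Psi:\bg\otimes VA(J)\to\bg\otimes A(J),\qquad Y\otimes Va\mapsto\beta(Y)\otimes a .
\]
If $J^2=0$, we extend $\Psi$ by zero on $\bg\otimes[J]$. For a square-zero ideal $\fa\subset A(R)$, such as $VA(J)$, we write the elements of $\ker(G(A(R))\to G(A(R)/\fa))$ as $1+Y$ with $Y\in\fg\otimes\fa$. Since $F$ kills $A(J)$, the map $\Phi$ is trivial on $P(A(R))\cap H(J)$. So for $h=1+Y$, Lemma~\ref{lem:Phi} gives
\begin{equation}\label{eq:lin}
h^{-1}U\Phi(h)=(1-Y+\Psi Y)\,U
\end{equation}
in each of the following two situations:
\begin{itemize}
\item $J^2=0$ and $Y\in(\bp\otimes[J])\oplus(\bg\otimes VA(J))$; these $h$ form all of $H(J)$.
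\item $Y\in\bg\otimes V^2A(J)$.
\end{itemize}

\begin{lem}\label{lem:linear}
Let $J$ be small, and let $m$ be as in Lemma~\ref{lem:fitting}.
\begin{enumerate}
\item If $J^2=0$, then $1-\Psi:\bg\otimes VA(J)\to\bg\otimes A(J)$ is injective, and the Teichm\"uller map identifies $(\bg/\fs)\otimes J$ with its cokernel.
\item In the Witt case, $1-\Psi$ is injective on $\bg\otimes V^{m+1}W(J)$, and this module is contained in $(1-\Psi)(\bg\otimes V^2W(J))$.
\end{enumerate}
\end{lem}
\begin{proof}
We first claim that for $i\geqslant0$,
\begin{equation}\label{eq:unitroot}
1-\Psi:\fs\otimes V^{i+1}A(J)\to\fs\otimes V^iA(J)\quad\text{is bijective.}
\end{equation}
Only the Witt case matters. There $\Psi$ is a bijection between these modules by Lemma~\ref{lem:fitting}. The series $-\sum_{j\geqslant1}\Psi^{-j}$ converges $V$-adically and inverts $1-\Psi$.

(1) The operator $\Psi$ is locally nilpotent on $(\bg/\fs)\otimes A(J)$. In the Witt case this holds because $\beta$ is nilpotent on $\bg/\fs$, and in the sheared case because $\Psi$ lowers the index in $\bigoplus V^n[J]$. So $1-\Psi$ is an automorphism of $(\bg/\fs)\otimes A(J)$, and it is the identity on $(\bg/\fs)\otimes[J]$. Now use \eqref{eq:unitroot} and the snake lemma.

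(2) For $Z\in\bg\otimes V^{m+1}W(J)$ we have $\Psi^mZ\in\fs\otimes VW(J)$. If $Z=\Psi Z$, then $Z=\Psi^mZ$, and $Z=0$ by \eqref{eq:unitroot}. In general $Z=(1-\Psi)\sum_{j<m}\Psi^jZ+\Psi^mZ$, and \eqref{eq:unitroot} applies to the last term.
\end{proof}

\subsection{Rigidity and lifting}
\begin{prop}\label{prop:rigid}
\begin{enumerate}
\item For every $R\in\Nilp$, the group $H(R)$ acts freely on $\tM(R)$.
\item If two points of $\pM(R)$ agree modulo a bounded ideal $J$, then they agree modulo a finitely generated, hence nilpotent, subideal of $J$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Let $h$ fix $(U,g)$. Then $h=1$ in $G(A(R)[1/\pi])$, so $h\in H(J)$ for a bounded $J$ by Lemma~\ref{lem:thick}(3). If $J^2=\pi J=0$, then $h=1$ by \eqref{eq:lin} and Lemma~\ref{lem:linear}(1), since $\bp\to\bg/\fs$ is split injective. By induction $h=1$ whenever $J$ is nilpotent.

For general $J$, induction reduces us to small $J$, and it suffices to show that $h=1$ modulo a finitely generated subideal of $J$. In the sheared case the Witt coordinates of $h-1$ generate such an ideal. In the Witt case we divide by their first $m+1$ coordinates. Then $h=1+Y$ with $Y\in\bg\otimes V^{m+1}W(J)$, and $Y=0$ by \eqref{eq:lin} and Lemma~\ref{lem:linear}(2).

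(2) Suppose first that $J$ is small. As $H(R)\to H(R/J)$ is surjective, the points have representatives $(U,g)$ and $(U',g)$ with $U'\equiv U$ modulo $A(J)$. The sheared case is again immediate. In the Witt case, after dividing by finitely many elements of $J$ we have $U'=(1+Z)U$ with $Z\in\bg\otimes V^{m+1}W(J)$. The pairs are then equivalent by \eqref{eq:lin} and Lemma~\ref{lem:linear}(2).

In general, choose $J'\subset J$ with $J/J'$ small and with $J'$ built from fewer small steps. The points agree modulo $J'+J''$ with $J''\subset J$ finitely generated, and induction applies to the image of $J'$ in $R/J''$.
\end{proof}

\begin{prop}\label{prop:lift}
The module $\cT_z$ depends only on the class of $z$, up to canonical isomorphism. If $J^2=\pi J=0$, then the lifts of any $x\in\pM(R/J)$ to $\pM(R)$ form a non-empty set, on which $\cT_x\otimes J$ acts simply transitively and functorially.
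\end{prop}
\begin{proof}
A representative of $x$ lifts to some $z=(U,g)\in\tM(R)$, and its other lifts are the pairs $((1+Z)U,g)$ with $Z\in\bg\otimes A(J)$. By freeness and the surjectivity of $H(R)\to H(R/J)$, the lifts of $x$ are the $H(J)$-orbits of these pairs. For $Y\in\bg\otimes J$ put
\[
z+Y=((1+[Y])U,g).
\]
By \eqref{eq:lin} and Lemma~\ref{lem:linear}(1), this defines a transitive action on the lifts of $x$, with stabiliser $(\bp\oplus\fs)\otimes J$.

For $h\in H(R)$ we have $(z+Y)h=zh+\Ad(h)^{-1}Y$. Apply this to the ring $R\oplus\varepsilon\bar R$ with $\varepsilon^2=0$ and the ideal $\varepsilon\bar R$. It shows that $\Ad(h)^{-1}$ carries the submodule $\bp\oplus\fs$ for $z$ to that for $zh$. We obtain isomorphisms $\cT_z\cong\cT_{zh}$ compatible with the actions. They are canonical because $H(R)$ acts freely.
\end{proof}

\section{Moduli of displays with a quasi-isogeny}\label{sec:moduli}
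\subsection{The moduli sheaves}
\begin{defn}
Let $\M$ be the sheafification of $\pM$. We denote it by $\RZ_{G,\mu,b}$ in the Witt case and by $\sRZ_{G,\mu,b}$ in the sheared case.
\end{defn}

The functor $R\mapsto X(R_\perf)$ is a sheaf, since perfection preserves tensor products and faithful flatness. So $(U,g)\mapsto g$ induces maps
\[
c:\M(R)\to X(R_\perf).
\]
Under $\sW(R)\to W(R)$, the sheared map $\Phi$ becomes the conjugate by $\mu^\sigma(u)$ of the Witt map $\Phi$, and $u=1$ in $W(R)[1/\pi]$. Hence $(U,g)\mapsto(U\mu^\sigma(u),g)$ defines a morphism
\begin{equation}\label{eq:compare}
\sRZ_{G,\mu,b}\to\RZ_{G,\mu,b}
\end{equation}
compatible with $c$.

\subsection{Deformation theory for the sheaves}
\begin{defn}
A \emph{tangent bundle of rank $n$} for a sheaf $\cF$ consists of the following.
\begin{itemize}
\item For each $x\in\cF(R)$, a projective $\bar R$-module $\cT_x$ of rank $n$, compatibly with base change.
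\item For each ideal $J\subset R$ with $J^2=\pi J=0$ and each $x\in\cF(R/J)$, a simply transitive action of $\cT_x\otimes J$ on the set of lifts of $x$ to $\cF(R)$, functorial in $(R,J,x)$. This set is required to be non-empty.
\end{itemize}
\end{defn}

\begin{prop}\label{prop:tangent}
The modules $\cT_z$ define a tangent bundle for $\M$.
\end{prop}
\begin{proof}
By flat descent, the modules and the actions of Proposition~\ref{prop:lift} extend from $\pM$ to $\M$. Let $x\in\M(R/J)$. Since covers lift, after replacing $R$ by a cover $x$ comes from $\pM(R/J)$, and then it has a lift. For the same reason, any two lifts of $x$ come, after a cover, from points of $\pM(R)$ with the same image in $\pM(R/J)$. So on the covers $R'$ of $R$, the lifts of $x$ form a torsor under the sheaf $R'\mapsto(\cT_x\otimes J)\otimes_RR'$. This sheaf is quasi-coherent, so the torsor is trivial.
\end{proof}

\subsection{Main Statements}
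\begin{thm}\label{thm:main}
Let $(G,\mu,b)$ be any datum.
\begin{enumerate}
\item The sheaves $\sRZ_{G,\mu,b}$ and $\RZ_{G,\mu,b}$ on $\Nilp$ are represented by separated formal schemes, locally formally of finite type and formally smooth over $\Ob$, of relative dimensions $d$ and $d-d_b$. In both cases the perfection of the reduced subscheme is $X^G_\mu(b)$.
\item The morphism \eqref{eq:compare} is formally smooth and a homeomorphism. It is an isomorphism if $d_b=0$.
\item Both formal schemes are functorial in the datum and compatible with products. Up to isomorphism they depend only on $G$, the $G(\Ob)$-conjugacy class of $\mu$ and the $\sigma$-conjugacy class of $b$.
\item If $G\subset G'$ is a closed subgroup and $(G',\mu,b)$ is also a datum, then the induced morphisms are monomorphisms. They are closed immersions if $G$ is reductive.
\end{enumerate}
\end{thm}

The proof occupies \S\ref{sec:descent} and \S\ref{sec:constr}.

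\begin{cor}
For $G$ reductive over $\Zp$, $\mu$ minuscule and any $b$, the Rapoport-Zink functor of B\"ultel and Pappas is represented by a formally smooth formal scheme locally formally of finite type over $W(k)$. In particular \cite[Conjecture~4.2.1]{BP} holds.
\end{cor}
\begin{proof}
Their functor gives the isomorphism classes of the fpqc quotient stack $[\tM/H]$ in the Witt case. By Proposition~\ref{prop:rigid}(1), it is the fpqc sheafification of $\pM$. A formal scheme is an fpqc sheaf, so this sheafification is $\RZ_{G,\mu,b}$.
\end{proof}

Now let $\OO=\Zp$. A datum is \emph{of Hodge type} if $G$ is a reductive closed subgroup of $\GL_n$, the weights of $\mu$ on $\Ob^n$ lie in $\{0,1\}$, and $b\in G(\Ob)\mu^\sigma(p)G(\Ob)$. Let $\BX$ be the $p$-divisible group with contravariant Dieudonn\'e module $(\Ob^n,b\sigma)$. In the notation of \cite{Kim}, our $\Zp^n$ is $\Lambda^*$ and our $\mu$ is $\mu^{-1}$.

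\begin{thm}\label{thm:hodge}
Let $(G,\mu,b)$ be of Hodge type, with $p$ arbitrary. Then $\sRZ_{G,\mu,b}$ is a formally smooth closed formal subscheme of $\RZ_\BX$. For any $R\in\Nilp$, a point $(\mathcal X,\iota)\in\RZ_\BX(R)$ lies in it if and only if, over some cover $R'$ with $R'/p$ semiperfect, the sheared display of $\mathcal X^\vee$ and the quasi-isogeny $\iota$ are given by matrices in $G(\sW(R'))$ and $G(\sW(R')[1/p])$. If $p>2$, it equals the closed formal subscheme of \cite[Theorem~4.9.1]{Kim}.
\end{thm}

We explain the matrices and prove this theorem in \S\ref{sec:hodge}.

\begin{rmk}
For $p=2$, the definition by crystalline tensors \cite[Definition~4.6]{Kim} has to be replaced. Take $\BX=\mathbb Q_2/\mathbb Z_2\times\mu_{2^\infty}$, and let $G$ be the diagonal torus, defined by an idempotent $e$. Every lift of $\BX$ to $\Ob$ carries $e$ on its crystal. The Hodge filtration of the lift with Serre-Tate parameter $\lambda\in1+2\Ob$ is stable under $e$ if and only if $\log\lambda=0$, that is, $\lambda=\pm1$. No formally smooth closed formal subscheme of $\widehat{\mathbb G}_m$ has exactly two $\Ob$-points.
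\end{rmk}

\begin{rmk}
The group $\Gamma$ in the proof of Lemma~\ref{lem:Phi} is defined for any $\mu$, and it acts on $\tM$ through $\tau$ and $\phi$. Without $1$-boundedness, however, the quotient stack need not be a sheaf. Let $G=\GL_2$ and $\mu(z)=\mathrm{diag}(1,z^2)$, let $U$ be the antidiagonal permutation matrix, and let $b=U\mu(\pi)$. Take $R=k[\varepsilon]/(\varepsilon^2)$ and $a\in A(\varepsilon R)$. Then the product of the two root elements with coordinates $(a,0)\in\cA_{-2}$ and $(0,a)\in\cA_2$ fixes $(U,1)$.
\end{rmk}

\section{Descent from the perfection}\label{sec:descent}
\subsection{Semiperfect rings}
Let $R$ be a semiperfect $k$-algebra, and let $\bar A$ be the image of $A(R)$ in $A(R)[1/\pi]$. By Lemma~\ref{lem:thick}, $\bar A=\varinjlim_mA(R_m)$. Let $\fk$ be the kernel of $\bar A\to W(R_\red)$.

\begin{lem}\label{lem:semiperf}
We have $\fk=\pi\fk$. For every smooth affine $\Ob$-scheme $Z$, the maps
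\[
Z(\bar A)\to Z(W(R_\red)),\qquad Z(\bar A[1/\pi])\to Z(W(R_\red)[1/\pi])
\]
are surjective.
\end{lem}
\begin{proof}
Let $R^\flat=\varprojlim_{\Fr}R$. The map $W(R^\flat)=\varprojlim_FW(R)\to A(R)$ is surjective. In the sheared case this holds because $F$ is surjective on $\hW(R)$, which lets us lift $(x,(y_n))$ one term at a time. It follows that $F$ is surjective on $A(R)$, so $I(R)=\tV F A(R)=\pi A(R)$. The same applies to each $R_m$.

An element of $\fk$ comes from $I(R_m)$ for some $m$. It is therefore $\pi a$ with $a\in\bar A$, and $a\in\fk$ because $W(R_\red)$ is torsion free. Thus $\fk=\pi\fk$, and $\fk$ is also the kernel of $\bar A[1/\pi]\to W(R_\red)[1/\pi]$.

The ring $W(R^\flat)$ is $\pi$-adically complete, and $R^\flat\to R_\red$ is an inverse limit of surjections with nil kernels. So $W(R^\flat)$ is henselian along the kernel of its map to $R_\red$, and hence along the kernel of its surjection onto $W(R_\red)$. The quotient pair $(\bar A,\fk)$ is then henselian. This property depends only on the non-unital ring $\fk$ \cite[Tag~09XI]{St}, so $(\bar A[1/\pi],\fk)$ is henselian too. Points of smooth affine schemes lift along henselian pairs \cite[Tag~0H74]{St}.
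\end{proof}

\begin{lem}\label{lem:colim}
The map $\varinjlim_m\pM(R_m)\to\pM(R_\red)$ is bijective.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:semiperf}, $G(\bar A[1/\pi])\to G(W(R_\red)[1/\pi])$ is surjective, and $G(\bar A)$ is the full preimage of $G(W(R_\red))$. The set $\varinjlim\tM(R_m)$ consists of the $g\in G(\bar A[1/\pi])$ with $g^{-1}bF(g)\mu^\sigma(\pi)^{-1}\in G(\bar A)$. It is therefore the full preimage of $\tM(R_\red)$. Likewise $\varinjlim H(R_m)$ is the full preimage of $H(R_\red)$. The groups act by right translation, so the quotients agree.
\end{proof}

\subsection{Arbitrary rings}
\begin{prop}\label{prop:perf}
\begin{enumerate}
\item For every $k$-algebra $R$, the map $c:\varinjlim_m\M(R_m)\to X(R_\perf)$ is bijective.
\item Let $R\in\Nilp$ and $x,x'\in\M(R)$ with $c(x)=c(x')$. Then there is a cover $R'$ of $R$ such that $x$ and $x'$ agree modulo a nilpotent ideal of $R'$.
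\end{enumerate}
\end{prop}
\begin{proof}
(1) The functor $R\mapsto R_m$ only twists the $k$-algebra structure by an automorphism of $k$, so it commutes with sheafification. Filtered colimits of sheaves are sheaves. The source is thus the sheafification of $R\mapsto\varinjlim\pM(R_m)$. Every $k$-algebra has a semiperfect cover. For semiperfect $R$, \'etale covers of $R_\red$ lift to semiperfect \'etale covers of $R$. So Lemmas~\ref{lem:colim} and~\ref{lem:perfpts} show that $c$ is locally injective and locally surjective.

(2) After a cover, $\bar R$ is semiperfect and $x,x'$ come from $\pM(R)$. By the same two lemmas they agree in $\pM(R/J_m(R))$ for some $m$. Now apply Proposition~\ref{prop:rigid}(2).
\end{proof}

\subsection{Formal arcs}
\begin{lem}\label{lem:hensel}
In the Witt case, $\M(R)=\pM(R)$ for every strictly henselian local ring $R$.
\end{lem}
\begin{proof}
Here $H$ and $\tM$ are sheaves, and the action is free, so the fibre of $\tM$ over a point of $\M(R)$ is an $H$-torsor. The group $H$ is the inverse limit of the smooth affine groups obtained from $G(W_n(-))$ by taking the preimage of $P$, and the transition maps are smooth and surjective. The torsor is therefore an inverse limit of smooth affine $R$-schemes, each surjective over $R$, along smooth surjections. Hence it has an $R$-point.
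\end{proof}

\begin{prop}\label{prop:arcs}
If $x,x'\in\M(k[[t]])$ agree modulo $t^n$ for every $n$, then $c(x)=c(x')$.
\end{prop}
\begin{proof}
By \eqref{eq:compare} it suffices to treat the Witt case. Choose representatives $(U,g)$ and $(U',g')$. For each $n$, a unique $h_n\in H(k[t]/t^n)$ carries the first to the second. These elements define $h\in H(k[[t]])$. After acting by $h$ we have $U=U'$, and $g=g'$ at $t=0$. Then $j=g'g^{-1}$ satisfies $bF(j)b^{-1}=j$. Embed $G$ in $\GL_n$ and apply Lemma~\ref{lem:const} to the isocrystal of $n\times n$ matrices. It shows that $j$ is constant over $k[[t]]_\perf$, and its value at $t=0$ is $1$.
\end{proof}

\section{Construction of the moduli spaces}\label{sec:constr}
\subsection{A representability criterion}
\begin{thm}\label{thm:crit}
Let $X$ be a perfect scheme, locally perfectly of finite type over $k$. Let $\cF$ be a sheaf with natural maps $c:\cF(R)\to X(R_\perf)$. Assume the following.
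\begin{enumerate}
\item[(a)] $\cF$ has a tangent bundle of rank $n$.
\item[(b)] For a reduced $k$-algebra $C$ of finite type, every point of $X(C_\perf)$ comes from $\cF(C_m)$ for some $m$.
\item[(c)] Two points of $\cF(R)$ with the same image under $c$ agree modulo a nilpotent ideal of some cover of $R$.
\item[(d)] Two points of $\cF(k[[t]])$ that agree modulo every power of $t$ have the same image under $c$.
\end{enumerate}
Then $\cF$ is represented by a formal scheme, locally formally of finite type and formally smooth of relative dimension $n$ over $\Ob$.
\end{thm}
\begin{proof}
For an affine open $X^\circ\subset X$, the preimage $\cF^\circ$ of $X^\circ$ is an open subfunctor of $\cF$. It suffices to show, for sufficiently small $X^\circ$, that $\cF^\circ$ is an affine formal scheme formally of finite type. Formal smoothness and the dimension then follow from (a).

\emph{Step 1: a chart.} By (b) we can write $X^\circ=\Spec C_\perf$, with $C$ reduced of finite type, so that the inclusion of $X^\circ$ is $c(y)$ for some $y\in\cF(C)$. Put $Y=\Spec C$. After shrinking, $\cT_y$ has a basis $e_1,\dots,e_n$. Choose a surjection
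\[
\Ob[x_1,\dots,x_r,z_1,\dots,z_n]\to C
\]
that kills the $z_j$. Let $B$ be the completion of the source along the kernel, let $\fb=\ker(B\to C)$, and put $\fS=\Spf B$. By (a), the point $y+\sum e_j\otimes z_j$ of $\cF(C[z]/(z)^2)$ lifts successively to a morphism $f:\fS\to\cF^\circ$.

We claim that
\begin{equation}\label{eq:etale}
(f,x):\fS\to\cF^\circ\times\mathbb A^r\quad\text{is formally \'etale.}
\end{equation}
Varying one coordinate to first order defines, by (a), a partial derivative of $f$, which is a section of $\cT_f$. By functoriality, these derivatives describe the effect of $f$ on lifts along any ideal $J$ with $J^2=\pi J=0$. Modulo $\fb$, the derivative of $(f,x)$ sends $\partial/\partial z_j$ to $(e_j,0)$, and sends $\partial/\partial x_i$ to a vector whose second component is the $i$th basis vector. So it is invertible, which proves \eqref{eq:etale}. In particular $f$ is formally smooth.

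\emph{Step 2: the chart is an epimorphism of sheaves.} Let $v\in\cF^\circ(R)$. After a cover, $\bar R$ is semiperfect, so $c(v)$ gives a map $C\to R_\red$. Lift it to a point $w\in\fS(R)$. Then $c(f(w))=c(v)$. By (c), after a further cover $f(w)$ and $v$ agree modulo a nilpotent ideal. As $f$ is formally smooth, $v$ lifts to $\fS$.

\emph{Step 3: the equivalence relation.} If $w,w'\in\fS(R)$ have $f(w)=f(w')$, then they induce the same map $C\to R_\perf$, so they agree modulo a nilpotent ideal. By \eqref{eq:etale}, $w'$ is determined by $w$ and the nilpotent elements $s_i=x_i(w')-x_i(w)$, and any nilpotent elements $s_i$ occur. Hence
\[
\fS\times_\cF\fS=\Spf B[[s_1,\dots,s_r]],\qquad Y\times_\cF\fS=\Spf D,\quad D=C[[s_1,\dots,s_r]],
\]
and the diagonal is given by $s=0$. Let $\tilde\rho:B\to B[[s]]$ and $\rho:B\to D$ be the maps given by the second projection. Then $Y\times_\cF Y=\Spf D_0$, where $D_0=D/\rho(\fb)D$, and $D_0/(s)=C$.

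Each $s_i$ is nilpotent in $D_0$. Otherwise Lemma~\ref{lem:arc} gives a continuous map $D_0\to k[[t]]$ that does not kill $s_i$. The two projections then give distinct points of $Y(k[[t]])$ whose images in $\cF$ agree modulo every power of $t$. This contradicts (d).

So $\rho(\fb)D$ is an ideal of definition of $D$, and $D_0$ is finite over $B$ through $\rho$. By completeness, $\rho$ is finite. The formal spectrum of $D\otimes_BD$ is
\[
Y\times_\cF Y\times_\cF\fS=\Spf D_0[[s'_1,\dots,s'_r]],
\]
and the multiplication map to $D$ is induced by $D_0\to C$. Its kernel is therefore nilpotent. Thus $\Spec D\to\Spec\rho(B)$ is finite, surjective and radicial. Such a map of $k$-schemes induces an isomorphism on perfections \cite[Lemma~3.8]{BS}. We conclude that there are a power $\ell$ of $p$ and elements $a_i\in B$ with
\begin{equation}\label{eq:slice}
\rho(a_i)=s_i^{\ell}\qquad(1\leqslant i\leqslant r).
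\end{equation}
Setting $s=0$ shows that $a_i\in\fb$.

\emph{Step 4: a finite flat slice.} Put $B'=B/(a_1,\dots,a_r)$ and $\fS'=\Spf B'$. Consider the $B$-algebra map $B[[t_1,\dots,t_r]]\to B[[s]]$ with $t_i\mapsto\tilde\rho(a_i)$. By \eqref{eq:slice}, modulo $\fb$ the target is free over the source on the monomials $s^\alpha$ with all $\alpha_i<\ell$. Both rings are $\fb$-adically complete and $B$-flat, so the same holds before reduction. Hence
\[
\fS\times_\cF\fS'=\Spf B[[s]]/(\tilde\rho(a_1),\dots,\tilde\rho(a_r))
\]
is finite free over $\fS$. Its closed fibres are $k[s]/(s_1^\ell,\dots,s_r^\ell)$, so it is a syntomic cover. With Step~2, this shows that $\fS'\to\cF^\circ$ is an epimorphism of sheaves.

Write $\fS'\times_\cF\fS'=\Spf B''$. The first projection makes $B''$ a finite free syntomic $B'$-algebra, and by symmetry so does the second. The map $B'\otimes_{\Ob}B'\to B''$ is surjective, because the $s_i$ are in its image. Tensor products of finite $B'$-modules need no completion, so $\Spec B''\rightrightarrows\Spec B'$ is a finite locally free equivalence relation. Let $B_0\subset B'$ be its ring of invariants. By \cite[Tag~03BM]{St}, $B'$ is finite locally free and faithfully flat over $B_0$, and $B''=B'\otimes_{B_0}B'$. By descent, $B_0$ is noetherian and $B_0\to B'$ is syntomic.

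\emph{Step 5: the quotient.} The preimage of $Y\subset\Spec B'$ under the first projection is $\Spec C[s]/(s_i^\ell)$, which is supported on the diagonal. So the closed subset $Y$ is stable under the equivalence relation. If $\fb_0=B_0\cap\fb B'$, it follows that $\fb_0B'$ is an ideal of definition of $B'$. The ring $B_0$ is $\fb_0$-adically complete, being a direct summand of $B'$. The ring $B_0/\fb_0$ is of finite type over $k$ by the Artin-Tate lemma, since $B_0/\fb_0\to C$ is finite and injective.

Now $\fS'\to\Spf B_0$ and $\fS'\to\cF^\circ$ are epimorphisms of sheaves with the same equivalence relation. Therefore $\cF^\circ\cong\Spf B_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1) and (2)]
Apply Theorem~\ref{thm:crit} to $\M$ and the scheme $X$ of Lemma~\ref{lem:ADLV}. Its hypotheses are Propositions~\ref{prop:tangent}, \ref{prop:perf} and~\ref{prop:arcs}. By Proposition~\ref{prop:perf}(1), $\M(R)=X(R)$ for perfect $R$. So the perfection of $\M_\red$ is $X$, and $\M$ is separated. This proves (1).

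The morphism \eqref{eq:compare} induces the identity on $X$. On tangent bundles it induces the surjection $\bg/\bp\to\bg/(\bp\oplus\bg_\infty)$, so it is formally smooth. Suppose that $d_b=0$. Then it is formally \'etale, hence a monomorphism by Proposition~\ref{prop:perf}(2). It is an epimorphism by Step~2, applied to its composites with the charts of $\sRZ_{G,\mu,b}$.
\end{proof}

\subsection{Independence of auxiliary choices and functoriality}
\begin{proof}[Proof of Theorem~\ref{thm:main}(3)]
The objects $H$, $\Phi$ and $\tM$ are functorial for homomorphisms that respect $\mu$ and $b$, and they commute with products. For $\gamma\in G(L)$, the map $(U,g)\mapsto(U,\gamma^{-1}g)$ identifies the spaces for $b$ and $\gamma^{-1}b\sigma(\gamma)$. For $\gamma\in G(\Ob)$, the map $(U,g)\mapsto(\gamma U\sigma(\gamma)^{-1},g\gamma^{-1})$ identifies those for $\mu$ and $\gamma\mu\gamma^{-1}$.
\end{proof}

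\subsection{Closedness}
\begin{proof}[Proof of Theorem~\ref{thm:main}(4)]
We mark the objects attached to $G'$ with a prime. At a geometric point the tangent space of $\M$ is $\bg/\bp$ in the sheared case and $\bg_{\mathrm{nil}}/\bp$ in the Witt case. The inclusion $\bg\subset\bg'$ commutes with $\beta$, and $\bp=\bg\cap\bp'$. So the map of tangent bundles is split injective, and $\M\to\M'$ is formally unramified. The map $X\to X'$ is a monomorphism, since $G$ is closed in $G'$. By Proposition~\ref{prop:perf}(2), $\M\to\M'$ is a monomorphism.

Let $G$ be reductive. Choose $G'\subset\GL_n$ as in \S\ref{subsec:ADLV}. Then $X$ is closed in $\Gr_{\GL_n}$, hence in $X'$. So $\M_\red\to\M'_\red$ is a finite monomorphism, that is, a closed immersion. An affine open $\Spf B'\subset\M'$ thus has an affine preimage $\Spf B$. Let $\fb'$ and $\fb$ be the largest ideals of definition. We claim that $\fb$ is nilpotent in $B/\fb'B$.

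If not, Lemma~\ref{lem:arc} gives a continuous map $\alpha:B/\fb'B\to k[[t]]$ with $\alpha(\fb)\ne0$. It defines compatible points $x_i\in\M(k[t]/t^i)$. Their images in $\M'$ are the reductions of a single point $x'\in\M'(k[[t]])$, given by $B'/\fb'\to k[[t]]$.

We show that $c(x')$ lies in $X$. For this we may pass to the Witt case by \eqref{eq:compare}. By Lemma~\ref{lem:hensel}, the $x_i$ have compatible representatives. These are given by some $U\in G(W(k[[t]]))$ and $g_0\in G(L)$, since $W(k[t]/t^i)[1/\pi]=L$. As in the proof of Proposition~\ref{prop:arcs}, $x'$ then has a representative $(U,g')$ with $g'=g_0$ at $t=0$. The reductive group $G_E$ is the stabiliser of a vector $v$ in a representation of $\GL_{n,E}$ \cite[Proposition~3.1]{Del}. We have
\[
bF(g'v)=g'U\mu^\sigma(\pi)v=g'v .
\]
By Lemma~\ref{lem:const}, $g'v$ is constant over $k[[t]]_\perf$, so it equals $g_0v=v$. Thus $g'$ is a point of $G$ there, and $c(x')$ lies in $X$.

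It follows that $x'$ factors through $\M_\red$. Since $\M\to\M'$ is a monomorphism, so do all the $x_i$. This contradicts $\alpha(\fb)\ne0$ and proves the claim.

So $\fb'B$ is an ideal of definition of $B$, and $\Spec B/\fb'B\to\Spec B'/\fb'$ is a finite monomorphism. Hence $B'/\fb'\to B/\fb'B$ is surjective, and by completeness so is $B'\to B$.
\end{proof}

\section{Comparison with moduli of $p$-divisible groups}\label{sec:hodge}
In this section $\OO=\Zp$, the datum is of Hodge type, and $A=\sW$.

\subsection{Review of sheared displays}
Suppose that $R_\red$ is perfect. A \emph{sheared display} over $R$ consists of a finite projective $A(R)$-module $M_0$, the preimage $M_1\subset M_0$ of a direct summand of $M_0\otimes R$, and $F$-linear maps $\phi_i:M_i\to M_0$. One requires that $\phi_1(M_1)$ generates $M_0$ and that $\phi_1(\tV(a)x)=a\phi_0(x)$. Over general rings, sheared displays are defined by descent. For odd $p$, the paper \cite{HL} uses $V$ in place of $\tV$; this only multiplies $\phi_1$ by the unit $u$.

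We use the following results of Hoff and Lau \cite[Theorems~A and~B, \S\S1.3--1.4]{HL}. For every $p$ and every $R\in\Nilp$, there is an additive equivalence between $p$-divisible groups and sheared displays over $R$, compatible with base change. If $R$ is artinian local with residue field $k$, then $A(R)=W(k)\oplus\hW(R)\subset W(R)$, and the equivalence is that of Zink and Lau. For such $R$, when $p>2$ or $R=k$, the display of $\mathcal X^\vee$ is the value $\mathbb D(\mathcal X)(A(R))$ of the contravariant Dieudonn\'e crystal, with $M_1$ given by the Hodge filtration and $\phi_0$ by the Frobenius \cite{Lau14}.

Write $\Ob^n=\Lambda_0\oplus\Lambda_1$ for the weight decomposition of $\mu$. A matrix $U\in\GL_n(A(R))$ defines the sheared display with $M_0=A(R)^n$ and
\[
M_1=(I(R)\otimes\Lambda_0)\oplus(A(R)\otimes\Lambda_1),\qquad\phi_0=U\mu^\sigma(\theta)F,
\]
and $\phi_1(\tV(a)x+y)=U(aF(x)+F(y))$ for $x\in\Lambda_0$ and $y\in A(R)\otimes\Lambda_1$.

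\begin{prop}\label{prop:GL}
There is an isomorphism $\sRZ_{\GL_n,\mu,b}\cong\RZ_\BX$.
\end{prop}
\begin{proof}
Both sides are sheaves, so we may restrict to rings $R$ with $\bar R$ semiperfect. Zariski locally, $M_0\otimes R$ has a basis adapted to the filtration, and this basis lifts to $M_0$. So each sheared display with the same ranks as that of $\BX^\vee$ is locally given by a matrix $U$. The isomorphisms from the display of $U'$ to that of $U$ are the $h\in H(R)$ with $U'=h^{-1}U\Phi(h)$.

It remains to identify the quasi-isogenies. For displays $M$ and $M'$ over $\bar R$, we claim that $\mathrm{Hom}(M,M')[1/p]$ is the set of linear maps $M_0[1/p]\to M'_0[1/p]$ that commute with $\phi_0$. A $p$-power multiple of such a map comes from a map $\gamma:M_0\to M'_0$ that commutes with $\phi_0$. As $p=\tV(1)$ in $A(\bar R)$, the map $p\gamma$ has image in $M_1'$. For $x\in M_1$ we have
\[
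\phi_1'(p\gamma x)=\phi'_0(\gamma x)=\gamma\phi_0(x)=p\gamma\phi_1(x).
\]
So $p\gamma$ is a morphism of displays, which proves the claim. Since $A(\bar R)[1/p]=A(R)[1/p]$, quasi-isogenies $\iota:\BX_{\bar R}\dashrightarrow\mathcal X_{\bar R}$ correspond to the $g\in\GL_n(A(R)[1/p])$ with $g^{-1}bF(g)=U\mu^\sigma(p)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hodge}}
Proposition~\ref{prop:GL} and Theorem~\ref{thm:main} give every assertion except the comparison with Kim's space, which we denote by $\mathfrak K$. Let $p>2$. By \cite[\S4.8]{Kim}, the subset $\mathfrak K(k)\subset\RZ_\BX(k)$ is $X(k)$. So it suffices to show that the two closed formal subschemes have the same completion at each point $(U_0,g_0)\in\tM(k)$.

By \cite[\S3.5, Theorem~3.6, \S4.8]{Kim}, the completion of $\mathfrak K$ at this point is Faltings's deformation space $\Spf S$. Here $S=\Ob[[t_1,\dots,t_d]]$, with the Frobenius lift $\sigma(t_i)=t_i^p$. The universal $p$-divisible group $\mathcal X$ has $\mathbb D(\mathcal X)(S)=S^n$, with Hodge filtration $S\otimes\Lambda_1$ and Frobenius $\gamma U_0\mu^\sigma(p)\sigma$, for some $\gamma\in G(S)$ that is $1$ at $t=0$.

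The Frobenius lift gives a map $\delta:S\to W(S)$ compatible with Frobenius, with $\delta(t_i)=[t_i]$. For each quotient $R$ of $S$ by a power of the maximal ideal, $\delta$ therefore induces a map $S\to A(R)$. By the crystal property, the sheared display of $\mathcal X_R^\vee$ has $M_0=A(R)^n$, with $M_1$ as above and $\phi_0=\delta(\gamma)U_0\mu^\sigma(p)F$. As $R$ varies, the matrices of these displays define an element $U\in\GL_n(W(S))$ with
\[
U\mu^\sigma(pu)=\delta(\gamma)U_0\mu^\sigma(p).
\]
Since $W(S)$ has no $p$-torsion, $U=\delta(\gamma)U_0\mu^\sigma(u)^{-1}$ is a point of $G$. The quasi-isogeny over $R$ is $g_0\in G(L)=G(A(R)[1/p])$. Hence $\Spf S\to\RZ_\BX$ factors through $\sRZ_{G,\mu,b}$.

Thus $S$ is a quotient of the completed local ring of $\sRZ_{G,\mu,b}$. Both are power series rings in $d$ variables over $\Ob$, so they are equal. \qed

\begin{thebibliography}{99}
\bibitem{Bar} S.~Bartling, \emph{$\mathcal G$-$\mu$-displays and local shtuka}, arXiv:2206.13194.
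\bibitem{BH} S.~Bartling and M.~Hoff, \emph{Moduli spaces of nilpotent displays}, arXiv:2404.10132.
\bibitem{BS} B.~Bhatt and P.~Scholze, \emph{Projectivity of the Witt vector affine Grassmannian}, Invent. Math. \textbf{209} (2017).
\bibitem{BP} O.~B\"ultel and G.~Pappas, \emph{$(G,\mu)$-displays and Rapoport-Zink spaces}, J. Inst. Math. Jussieu \textbf{19} (2020); arXiv:1702.00291.
\bibitem{CGP} B.~Conrad, O.~Gabber and G.~Prasad, \emph{Pseudo-reductive groups}, 2nd ed., Cambridge Univ. Press, 2015.
\bibitem{Dan} P.~Daniels, \emph{A Tannakian framework for $G$-displays and Rapoport-Zink spaces}, Int. Math. Res. Not. (2021); arXiv:1906.00899.
\bibitem{Del} P.~Deligne, \emph{Hodge cycles on abelian varieties}, in Lecture Notes in Math. 900, Springer, 1982.
\bibitem{Dri} V.~Drinfeld, \emph{Ring stacks conjecturally related to the stacks $\mathrm{BT}_n^{G,\mu}$}, preprint, 2025.
\bibitem{FF} L.~Fargues and J.-M.~Fontaine, \emph{Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque \textbf{406} (2018).
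\bibitem{GM} Z.~Gardner and K.~Madapusi, \emph{An algebraicity conjecture of Drinfeld and the moduli of $p$-divisible groups}, arXiv:2412.10226.
\bibitem{HV} P.~Hamacher and E.~Viehmann, \emph{Irreducible components of minuscule affine Deligne-Lusztig varieties}, Algebra Number Theory \textbf{12} (2018). See also their \emph{Finiteness properties of affine Deligne-Lusztig varieties}, Doc. Math. \textbf{25} (2020).
\bibitem{HL} M.~Hoff and E.~Lau, \emph{Sheared displays and $p$-divisible groups}, arXiv:2601.12565.
\bibitem{HP} B.~Howard and G.~Pappas, \emph{Rapoport-Zink spaces for spinor groups}, Compos. Math. \textbf{153} (2017).
\bibitem{Ito} K.~Ito, \emph{Deformation theory for prismatic $G$-displays}, arXiv:2306.05361.
\bibitem{Kim} W.~Kim, \emph{Rapoport-Zink spaces of Hodge type}, Forum Math. Sigma \textbf{6} (2018); arXiv:1308.5537.
\bibitem{Lau14} E.~Lau, \emph{Relations between Dieudonn\'e displays and crystalline Dieudonn\'e theory}, Algebra Number Theory \textbf{8} (2014).
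\bibitem{Lau21} E.~Lau, \emph{Higher frames and $G$-displays}, Algebra Number Theory \textbf{15} (2021).
\bibitem{PR} G.~Pappas and M.~Rapoport, \emph{On integral local Shimura varieties}, arXiv:2204.02829.
\bibitem{RZ} M.~Rapoport and Th.~Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Stud. 141, Princeton Univ. Press, 1996.
\bibitem{SW} P.~Scholze and J.~Weinstein, \emph{Berkeley lectures on $p$-adic geometry}, Ann. of Math. Stud. 207, Princeton Univ. Press, 2020.
\bibitem{Shen} X.~Shen, \emph{On some generalized Rapoport-Zink spaces}, Canad. J. Math. \textbf{72} (2020).
\bibitem{St} The Stacks Project Authors, \emph{The Stacks Project}, \url{https://stacks.math.columbia.edu}.
\bibitem{Zhu} X.~Zhu, \emph{Affine Grassmannians and the geometric Satake in mixed characteristic}, Ann. of Math. \textbf{185} (2017).
\bibitem{Zink} Th.~Zink, \emph{The display of a formal $p$-divisible group}, Ast\'erisque \textbf{278} (2002).
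\end{thebibliography}
\end{document}
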